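\documentclass{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\ip}[2]{\langle #1\,|\,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Double phase systems in the sharp range]{Partial regularity for degenerate double phase systems: the sharp range of exponents and the size of the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider degenerate elliptic systems with growth $H(x,t)=t^p+a(x)t^q$, where $1<p\le q$ and $0\le a\in C^{0,\alpha}$. Partial H\"older continuity of the gradient is known when $\frac qp\le1+\frac\alpha n$. We prove it whenever $(n-1-p)q\le p(n-1+\alpha)$, hence for every $q$ if $p\ge n-1$, and we show that it fails for all other exponents. In this range the singular set is negligible for the Hausdorff measure of dimension $n-\min\{2,\frac{\alpha p}{q-p}\}$. For the scalar model equation we determine the optimal bound on the dimension of the singular set for all $n,p,q,\alpha$.
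\end{abstract}

\keywords{Double phase; degenerate system; partial regularity; singular set; Lavrentiev phenomenon.}
\maketitle

\section{Introduction}

The subject of this paper is the size of the singular set of solutions to
\begin{equation}\label{system}
\Div A(x,Du)=0\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, and $u:\Omega\to\R^N$, $N\ge1$. The growth of $A:\Omega\times\R^{N\times n}\to\R^{N\times n}$ is described by
\begin{equation}\label{H}
H(x,t):=t^p+a(x)t^q,\qquad 1<p\le q,\qquad 0\le a\le L,\qquad |a(x)-a(y)|\le L|x-y|^\alpha,
\end{equation}
with $\alpha\in(0,1]$. Namely, $A(x,\cdot)$ is continuous, of class $C^1$ away from the origin, and satisfies
\begin{gather}
|A(x,\xi)|+|\xi||D_\xi A(x,\xi)|\le LH'(x,|\xi|),\tag{A1}\label{A1}\\
\ip{D_\xi A(x,\xi)\lambda}{\lambda}\ge\nu H''(x,|\xi|)|\lambda|^2\tag{A2}\label{A2}
\end{gather}
for some $0<\nu\le L$, where primes denote derivatives in $t$. As in \cite{OSS}, a \emph{weak solution} is a map $u\in W^{1,1}(\Omega;\R^N)$ with $H(\cdot,|Du|)\in L^1(\Omega)$ such that
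\[
\int_\Omega\ip{A(x,Du)}{D\zeta}\dx=0\qquad\text{for all }\zeta\in W_0^{1,1}(\Omega;\R^N)\text{ with }H(\cdot,|D\zeta|)\in L^1(\Omega).
\]
Its \emph{singular set} $\Sigma_u$ is the relatively closed set of those points of $\Omega$ in no neighbourhood of which $Du$ is continuous. The \emph{model case} is
\begin{equation}\label{model}
A(x,\xi)=H'(x,|\xi|)\frac{\xi}{|\xi|},
\end{equation}
in which the weak solutions are the minimizers of Zhikov's energy $\int_\Omega H(x,|Du|)\dx$, see \cite{Zh}.

In the model case, Baroni, Colombo and Mingione \cite{CM1,BCM} proved that $\Sigma_u=\emptyset$ if
\begin{equation}\label{oldgap}
\frac qp\le1+\frac\alpha n,
\end{equation}
and for bounded scalar minimizers the condition $q\le p+\alpha$ suffices \cite{CM2}. Singular minimizers were constructed in \cite{ELM,FMM,BDS1,BDS2} by means of the Lavrentiev phenomenon. By results of Balci, Diening and Surnachev \cite{BDS1} and of H\"ast\"o and Ok \cite{HO}, the threshold for this phenomenon is
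\[
q_\flat:=p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}.
\]

General systems may have singular solutions even when $a\equiv0$, and one asks instead whether $|\Sigma_u|=0$. For degenerate problems with $p$-growth this was proved by Duzaar and Mingione \cite{DM}; see \cite{DLSV,CO} for Orlicz growth. Ok, Scilla and Stroffolini \cite{OSS} proved that $|\Sigma_u|=0$ for \eqref{system}, assuming \eqref{oldgap}, \eqref{A1}, \eqref{A2} and the conditions \eqref{A3}--\eqref{A5} below. Jeong and Ok \cite{JO} then treated quasiconvex functionals, again under \eqref{oldgap}, and Chang and Zheng \cite{CZ} treated double phase Orlicz growth under a corresponding gap condition. As for the Hausdorff dimension, fractional differentiability gives the bound $n-2\beta_0$ for single phase systems which are $\beta_0$-H\"older continuous in $x$; see Mingione \cite{Min} and Diening and Ettwein \cite{DE}.

We show that partial regularity holds far beyond \eqref{oldgap}, and may hold in the presence of the Lavrentiev phenomenon. Its exact threshold is
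\[
q_\sharp:=\frac{p(n-1+\alpha)}{n-1-p}\quad\text{if }p<n-1,\qquad q_\sharp:=\infty\quad\text{if }p\ge n-1 .
\]
For example, if $p=2$ and $\alpha=1$, then $q$ is unrestricted for $n=2,3$, while for $n=4$ the bound $q\le5/2$ becomes $q\le8$.

The proof in \cite{OSS} starts from the higher integrability of $H(\cdot,|Du|)$, which may fail in our range \cite{BDS2}. We start instead from a weighted Sobolev inequality on spheres. We combine it with cut-off functions whose gradient is carried by well chosen spheres. This device is due to Bella and Sch\"affner \cite{BS}; Hirsch and Sch\"affner \cite{HS} used it to prove that scalar minimizers with $(p,q)$-growth are locally bounded if $\frac1q\ge\frac1p-\frac1{n-1}$, which is formally the condition $q\le q_\sharp$ with $\alpha=0$. The outcome is a reverse H\"older inequality with a superlinear error term. It self-improves only up to a finite level, but this is enough to compare $u$, by Lipschitz truncation, with a solution of a frozen system. We then use the alternative between a nondegenerate and a degenerate regime from \cite{DM,CO,OSS}, and a covering argument in the spirit of Federer's dimension reduction.

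The results are stated in Section~\ref{sec:main}, and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:cacc} contains the reverse H\"older and comparison estimates, and Section~\ref{sec:decay} the decay estimates. The two theorems are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

\subsection{Main results}\label{sec:main}

Our remaining assumptions on $A$ are those of \cite{OSS}. For some $\beta_0\in(0,1)$,
\begin{gather}
|A(x,\xi)-A(y,\xi)|\le L|x-y|^{\beta_0}\big(H'(x,|\xi|)+H'(y,|\xi|)\big)+L|a(x)-a(y)||\xi|^{q-1},\tag{A3}\label{A3}\\
|D_\xi A(x,\xi+\lambda)-D_\xi A(x,\xi)|\le L\Big(\frac{|\lambda|}{|\xi|}\Big)^{\beta_0}H''(x,|\xi|)\qquad\text{if }|\lambda|\le\tfrac12|\xi|,\tag{A4}\label{A4}
\end{gather}
and for each $\delta>0$ there is $\kappa(\delta)>0$ with
\begin{equation}
\Big|A(x,\xi)-H'(x,|\xi|)\frac{\xi}{|\xi|}\Big|\le\delta H'(x,|\xi|)\qquad\text{if }0<|\xi|\le\kappa(\delta).\tag{A5}\label{A5}
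\end{equation}
The field \eqref{model} satisfies \eqref{A1}--\eqref{A5} with suitable constants. We call $n,N,p,q,\alpha,\beta_0,\nu,L$ the \emph{data}, and set
\[
d_*:=n-\frac{\alpha p}{q-p}\qquad(d_*:=-\infty\text{ if }q=p).
\]
Thus \eqref{oldgap} is the condition $d_*\le0$. For $d\le0$, the statement $\Ha^d(S)=0$ means that $S=\emptyset$.

\begin{theorem}\label{thm1}
Assume \eqref{H}, \eqref{A1}--\eqref{A5} and $q\le q_\sharp$, that is,
\begin{equation}\label{gap}
(n-1-p)\,q\le p\,(n-1+\alpha).
\end{equation}
There exist $\beta,\varepsilon_0\in(0,1)$, depending only on the data, such that every weak solution to \eqref{system} satisfies $Du\in C^{0,\beta}_{\rm loc}(\Omega\setminus\Sigma_u;\R^{N\times n})$, and $\Sigma_u=\Sigma_1\cup\Sigma_2$ with
\[
\Sigma_1\subset\{a=0\},\qquad \Ha^{d_*}(\Sigma_1)=0,\qquad \Ha^{n-2-\varepsilon_0}(\Sigma_2)=0 .
\]
In particular, $\Ha^{\max\{n-2,\,d_*\}}(\Sigma_u)=0$ and $|\Sigma_u|=0$. In the model case $\Sigma_2=\emptyset$.
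\end{theorem}

Both \eqref{gap} and the exponent $d_*$ are optimal, already for the scalar model equation.

\begin{theorem}\label{thm2}
Let $N=1$ and let $A$ be given by \eqref{model}.
\begin{itemize}
\item[(i)] If $q\le\min\{q_\flat,q_\sharp\}$, then $\Sigma_u=\emptyset$ for every $a$ as in \eqref{H} and every weak solution $u$.
\item[(ii)] If $q>q_\flat$, then $d_*>0$, and for every $d\in(0,d_*)$ there are a cube $\Omega$, a coefficient $0\le a\in C^{0,\alpha}(\overline\Omega)$ and a weak solution $u$ with $\Ha^d(\Sigma_u)>0$.
\item[(iii)] If $q>q_\sharp$, then for every $\varepsilon>0$ there are a cube $\Omega$, a coefficient $0\le a\in C^{0,\alpha}(\overline\Omega)$ and a weak solution $u$ with $|\Sigma_u|>(1-\varepsilon)|\Omega|$.
\end{itemize}
\end{theorem}

\begin{remark}
The maps $(u,0,\dots,0)$ extend (ii) and (iii) to every $N$. Hence partial regularity holds for the class \eqref{A1}--\eqref{A5} \emph{if and only if} \eqref{gap} holds. Theorem~\ref{thm1} also improves on \cite{OSS} under \eqref{oldgap}: in that case $\Ha^{n-2-\varepsilon_0}(\Sigma_u)=0$, and $\Sigma_u=\emptyset$ if $n=2$. The bound on $\Sigma_2$ relies on the scale invariant form of \eqref{A4}. This set accounts for the singularities that autonomous systems already have, and we do not claim that its bound is optimal.
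\end{remark}

\section{Preliminaries and auxiliary results}\label{sec:prelim}

\subsection{Basic notation}
Unless otherwise stated, constants $c$ and those implicit in $\lesssim$ and $\sim$ depend only on the data. If $B=B_r(x_0)$, then $tB:=B_{tr}(x_0)$; also $B_r:=B_r(0)$. We write $(F)_B$ for the mean of $F$ on $B$, and
\[
E(F;B):=\fint_B|F-(F)_B|^2\dx,\qquad \Psi(F;B):=\fint_B|F|^2\dx=E(F;B)+|(F)_B|^2 .
\]
For a ball $B\Subset\Omega$, let $x_B$ be a minimum point of $a$ on $\overline B$, and let $a_B:=a(x_B)$ and $H_B:=H(x_B,\cdot)$. Finally,
\[
m:=n-1,\qquad \vartheta:=\max\Big\{\frac1p,\frac n{n+p}\Big\}\in(0,1).
\]

\subsection{Some basic facts on $N$-functions}
Below, $\varphi(t)=b_1t^p+b_2t^q$ with $b_1>0$ and $b_2\ge0$; no constant depends on $b_1$ or $b_2$. The shifted functions $\varphi_b$, $b\ge0$, are defined by $\varphi_b(0)=0$ and $\varphi_b'(t)=\varphi'(b+t)\frac t{b+t}$. We use the bijection
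\[
V_\varphi(\xi):=\varphi(|\xi|)^{1/2}\frac{\xi}{|\xi|},\qquad V_\varphi(0):=0,
\]
of $\R^{N\times n}$. We call a field $A_0=A_0(\xi)$ \emph{$\varphi$-elliptic} if it satisfies \eqref{A1} and \eqref{A2} with $\varphi$ in place of $H(x,\cdot)$. For such fields (see \cite{DE}),
\begin{equation}\label{V}
\begin{gathered}
\ip{A_0(P)-A_0(Q)}{P-Q}\sim|V_\varphi(P)-V_\varphi(Q)|^2\sim\varphi_{|Q|}(|P-Q|)\sim\varphi''(|P|+|Q|)|P-Q|^2,\\
|A_0(P)-A_0(Q)|\lesssim\varphi'_{|Q|}(|P-Q|).
\end{gathered}
\end{equation}
It is more usual to define $V_\varphi$ with $t\varphi'(t)$ in place of $\varphi(t)$. Both versions satisfy \eqref{V}, so they are interchangeable in the results quoted below. Treating the two powers separately, we have Young's inequality
\begin{equation}\label{young}
\eta^{q-1}\varphi'(t_1)t_2\le\varepsilon\eta^q\varphi(t_1)+c_\varepsilon\varphi(t_2),\qquad \eta\in[0,1],\ \varepsilon>0,
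\end{equation}
and, on a ball $B$ of radius $r$, the Sobolev--Poincar\'e inequality
\begin{equation}\label{SP}
\fint_B\varphi\Big(\frac{|w-(w)_B|}r\Big)\dx\le c\Big(\fint_B\varphi(|Dw|)^\vartheta\dx\Big)^{1/\vartheta}.
\end{equation}
The mean $(w)_B$ can be omitted if $w$ vanishes on a fixed proportion of $B$.

\subsection{A truncated Gehring lemma}
For $\omega=0$ and $\Lambda\to\infty$ the next statement is Gehring's lemma, whose usual proof we follow.

\begin{lemma}\label{gehring}
Let $\theta\in(0,1)$, $c_0\ge1$ and $\omega\ge0$. Let $f\ge0$ satisfy $\fint_{B_1}f\dx\le1$ and
\[
\fint_Bf\dx\le c_0\Big(\fint_{4B}f^\theta\dx\Big)^{1/\theta}+\omega\Big(\fint_{4B}f\dx\Big)^{q/p}\qquad\text{whenever }4B\Subset B_1 .
\]
There are $\sigma\in(0,1)$ and $c$, depending only on $n,\theta,c_0$, such that
\[
\int_{B_{1/2}}f\min\{f,\Lambda\}^\sigma\dx\le c\qquad\text{for every }\Lambda>0\text{ with }\omega\Lambda^{(q-p)/p}\le\tfrac12 .
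\]
\end{lemma}

\begin{proof}
Let $\frac12\le\rho<\rho'\le1$, $t_0:=(20/(\rho'-\rho))^n$ and $t_0<t\le\Lambda$. The mean of $f$ is at most $t_0$ on every ball with centre in $B_\rho$ and radius between $(\rho'-\rho)/20$ and $\rho'-\rho$. Hence almost every point of $B_\rho\cap\{f>t\}$ is the centre of a ball $B$ with $20B\subset B_{\rho'}$, $(f)_B=t$ and $(f)_{kB}\le t$ for $1\le k\le20$. For this ball the last term in the hypothesis is at most $t/2$. Therefore $t^\theta\le c\fint_{4B}f^\theta\dx$, and
\[
\int_{20B}f\dx\le t|20B|\le ct^{1-\theta}\int_{4B\cap\{cf>t\}}f^\theta\dx .
\]
Vitali's lemma, applied to the balls $4B$, gives
\[
\int_{B_\rho\cap\{f>t\}}f\dx\le ct^{1-\theta}\int_{B_{\rho'}\cap\{cf>t\}}f^\theta\dx .
\]
For $t\le t_0$ we bound the left-hand side by $|B_1|$. We multiply by $\sigma t^{\sigma-1}$ and integrate over $(0,\Lambda)$. The finite quantity $I(\rho):=\int_{B_\rho}f\min\{f,\Lambda\}^\sigma\dx$ then satisfies $I(\rho)\le|B_1|t_0+c\sigma I(\rho')$. We choose $\sigma$ with $c\sigma\le\frac12$ and apply the iteration lemma \cite[Lemma~6.1]{Giu}.
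\end{proof}

\subsection{Autonomous systems and approximation results}

\begin{lemma}\label{auto}
Let $A_0$ be $\varphi$-elliptic, let $v\in W^{1,\varphi}(B;\R^N)$ solve $\Div A_0(Dv)=0$ in a ball $B$ of radius $r$, and let $W:=V_\varphi(Dv)$. There are $s_1>1$ and $\gamma\in(0,1)$, depending only on the data, such that:
\begin{itemize}
\item[(a)] $\big(\fint_{B/2}|W-Z|^{2s_1}\dx\big)^{1/s_1}\le c\fint_B|W-Z|^2\dx$ for every $Z\in\R^{N\times n}$;
\item[(b)] $W\in W^{1,2}_{\rm loc}(B)$ and $r^2\fint_{B/2}|DW|^2\dx\le c\Psi(W;B)$;
\item[(c)] if $A_0(\xi)=\varphi'(|\xi|)\xi/|\xi|$, then $E(W;\tau B)\le c\tau^{2\gamma}E(W;B)$ for $0<\tau\le1$.
\end{itemize}
\end{lemma}

Part (b) is \cite[Theorem~11]{DE} and (c) is \cite[Theorem~6.4]{DSV1}. For (a), write $Z=V_\varphi(Q)$. By \eqref{V}, $v-Qx$ solves a system with $\varphi_{|Q|}$-growth and coercivity. So (a) follows from Caccioppoli's inequality, the Sobolev--Poincar\'e inequality for $\varphi_{|Q|}$ \cite[Theorem~7]{DE} and Gehring's lemma.

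Next we recall the $\mathcal A$-harmonic approximation \cite[Theorem~14]{DLSV}, in the form of \cite[Lemma~2.7]{CO}.

\begin{lemma}\label{Aharm}
Let $\mathcal A$ be a constant elliptic bilinear form on $\R^{N\times n}$, let $\psi$ be an $N$-function with $\psi,\psi^*\in\Delta_2$, and let $s_1>1$ and $\varepsilon>0$. There is $\delta>0$, depending only on $n,N,s_1,\varepsilon$, the bounds of $\mathcal A$ and the $\Delta_2$-constants, with the following property. If $\mu>0$ and $w\in W^{1,\psi}(B;\R^N)$ satisfy
\[
\Big(\fint_B\psi(|Dw|)^{s_1}\dx\Big)^{1/s_1}\le\psi(\mu),\qquad\Big|\fint_B\ip{\mathcal ADw}{D\zeta}\dx\Big|\le\delta\mu\|D\zeta\|_\infty
\]
for all $\zeta\in C_0^\infty(B;\R^N)$, then the solution $h\in w+W_0^{1,\psi}(B;\R^N)$ of $\Div(\mathcal ADh)=0$ satisfies $\fint_B\psi(|Dw-Dh|)\dx\le\varepsilon\psi(\mu)$.
\end{lemma}

The last tool is the Lipschitz truncation of Acerbi and Fusco. The version below is \cite[Theorem~3.2]{DSV2} combined with the weak type estimate for the maximal function.

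\begin{lemma}\label{trunc}
For $w\in W_0^{1,p}(B;\R^N)$ and $K>0$ there is $w_K\in W_0^{1,\infty}(B;\R^N)$ with
\[
|Dw_K|\le cK\qquad\text{and}\qquad|\{Dw_K\ne Dw\}|\le\frac cK\int_{\{|Dw|>K/2\}}|Dw|\dx .
\]
\end{lemma}

\section{Caccioppoli, reverse H\"older and comparison estimates}\label{sec:cacc}

In Sections~\ref{sec:cacc}--\ref{sec:proof1} the assumptions of Theorem~\ref{thm1} are in force and $u$ is a weak solution.

\subsection{A weighted Sobolev inequality on spheres}
Condition \eqref{gap} enters the proof only through the next lemma.

\begin{lemma}\label{sphere}
Let $S=\partial B_\rho$ with $1\le\rho\le2$, and let $b:S\to[0,\infty)$ satisfy $|b(x)-b(y)|\le\ell|x-y|^\alpha$ with $\ell>0$. Then for $w\in W^{1,p}(S;\R^N)$,
\[
\int_Sb|w|^q\le c\Big(\int_S(b|Dw|^q)^\vartheta\Big)^{1/\vartheta}+c\,\big(\min_Sb\big)\Big(\int_S|w|\Big)^q+c\,\ell\,\|w\|^q_{W^{1,p}(S)},
\]
where $Dw$ is the tangential gradient and the integrals are taken with respect to $\Ha^m$.
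\end{lemma}

\begin{proof}
Dividing by $\ell$, we may assume $\ell=1$. Note that $q\vartheta\ge\max\{1,\frac{mq}{m+q}\}$, so $W^{1,q\vartheta}$ embeds into $L^q$ in dimension $m$. If $\min b\ge1$, then $b\le5\min b$, and the claim follows from the Sobolev--Poincar\'e inequality on $S$.

Otherwise $b\le5$. If $b(x)>0$, let $r_x:=(b(x)/10)^{1/\alpha}\le\frac12$. On the cap $S\cap B_{r_x}(x)$ we have $9r_x^\alpha\le b\le11r_x^\alpha$. By Vitali's lemma, $\{b>0\}$ is covered by countably many such caps $D_i$, of radii $r_i$, for which the concentric caps of radii $r_i/5$ are disjoint. Caps that meet have comparable radii, so the $D_i$ have bounded overlap.

Let $k:=\max\{1,\frac{mq}{m+\alpha}\}\le q$. The Sobolev--Poincar\'e inequality on $D_i$ gives
\[
\int_{D_i}b|w|^q\le c\,r_i^{m+q-m/\vartheta}\Big(\int_{D_i}(b|Dw|^q)^\vartheta\Big)^{1/\vartheta}+c\,r_i^{m+\alpha-mq/k}\Big(\int_{D_i}|w|^k\Big)^{q/k}.
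\]
Both exponents of $r_i$ are nonnegative. Since $1/\vartheta\ge1$ and $q/k\ge1$, summation yields
\[
\int_Sb|w|^q\le c\Big(\int_S(b|Dw|^q)^\vartheta\Big)^{1/\vartheta}+c\|w\|_{L^k(S)}^q .
\]
Finally, \eqref{gap} gives $(m-p)k\le mp$, and so $W^{1,p}(S)$ embeds into $L^k(S)$.
\end{proof}

\subsection{Caccioppoli and reverse H\"older type estimates}
In this subsection only \eqref{A1} and \eqref{A2} are required of $A$, and $\ell>0$ is any $\alpha$-H\"older constant of $a$.

\begin{lemma}\label{cacc}
Let $B_2\Subset\Omega$. Let $w=u-k$ with $k\in\R^N$, or $w=(u-k)_+$ if $N=1$. Then for $1\le\rho<\rho'\le2$,
\[
\int_{B_\rho}H(x,|Dw|)\dx\le\frac c{(\rho'-\rho)^{c}}\bigg[\Big(\int_{B_{\rho'}}H(x,|Dw|)^\vartheta\dx\Big)^{1/\vartheta}+H_{B_2}\Big(\int_{B_{\rho'}}|w|\dx\Big)+\ell\|w\|^q_{W^{1,p}(B_{\rho'})}\bigg].
\]
\end{lemma}

\begin{proof}
Consider the three functions $H(x,|Dw|)^\vartheta$, $|w|$ and $|w|^p+|Dw|^p$. Let $T$ be the set of $t\in(\rho,\rho')$ for which the integral of each of them over $\partial B_t$ is at most $6/(\rho'-\rho)$ times its integral over $B_{\rho'}$. By Chebyshev's inequality, $|T|\ge(\rho'-\rho)/2$. Set
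\[
\eta(x):=\frac{|T\cap(|x|,\infty)|}{|T|}.
\]
This function is Lipschitz, equals $1$ on $B_\rho$, vanishes outside $B_{\rho'}$, and satisfies $|D\eta|\le\frac2{\rho'-\rho}\mathbf 1_T(|x|)$ almost everywhere.

For almost every $t\in T$ we estimate $\int_{\partial B_t}|w|^p$ by the Sobolev--Poincar\'e inequality with exponent $p\vartheta$. We estimate $\int_{\partial B_t}a|w|^q$ by Lemma~\ref{sphere}, using $\min_{\partial B_t}a\le a_{B_2}+4\ell$. Integrating over $T$, we find that $\int H(x,|w||D\eta|)\dx$ is bounded by the right-hand side of the claim. In particular it is finite, so $\eta^qw$ is an admissible test function. By \eqref{A1} and \eqref{V},
\[
\int\eta^qH(x,|Dw|)\dx\le c\int\eta^{q-1}H'(x,|Dw|)|w||D\eta|\dx,
\]
and \eqref{young} completes the proof.
\end{proof}

We take $w=u-(u)_{B_2}$, $\rho=1$ and $\rho'=2$, and use Poincar\'e's inequality and $p\vartheta\ge1$. After rescaling we obtain, for every ball $B$ of radius $r$ with $2B\Subset\Omega$,
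\begin{equation}\label{RH}
\fint_BH(x,|Du|)\dx\le c\Big(\fint_{2B}H(x,|Du|)^\vartheta\dx\Big)^{1/\vartheta}+c\,\ell r^\alpha\Big(\fint_{2B}|Du|^p\dx\Big)^{q/p}.
\end{equation}

\subsection{Comparison with the frozen system}
From now on we work with the single function
\[
G(x):=V_{H(x,\cdot)}(Du(x)),\qquad|G|^2=H(\cdot,|Du|),
\]
and we write $E(B):=E(G;B)$ and $\Psi(B):=\Psi(G;B)$. For a ball $B\Subset\Omega$ of radius $r$ we set
\[
\omega(B):=r^{\beta_0}+r^\alpha\min\big\{\Psi(B)^{(q-p)/p},\,1/a_B\big\},
\]
with the conventions $0^0=1$ and $1/0=\infty$.

\begin{lemma}\label{comp}
There is $\sigma_0\in(0,\frac1{2q})$, depending only on the data, with the following property. For every ball $B\Subset\Omega$ there is a solution $v\in W^{1,H_B}(B/4;\R^N)$ of $\Div A(x_B,Dv)=0$ in $B/4$ such that $W:=V_{H_B}(Dv)$ satisfies
\[
\fint_{B/4}|G-W|^2\dx\le c\,\omega(B)^{\sigma_0}\Psi(B).
\]
\end{lemma}

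\begin{proof}
Write $B=B_r(x_0)$, $\omega=\omega(B)$, $\Psi=\Psi(B)$, $\varphi=H_B$, $V=V_\varphi$ and $A_0=A(x_B,\cdot)$. We may assume that $\Psi>0$ and that $\omega$ is smaller than a constant depending on the data, since otherwise $v=0$ works. Let $v\in u+W_0^{1,\varphi}(B/4;\R^N)$ solve $\Div A_0(Dv)=0$; it exists by the theory of monotone operators. Testing with $u-v$ gives
\begin{equation}\label{energy}
\int_{B/4}\varphi(|Dv|)\dx\le c\int_{B/4}\varphi(|Du|)\dx .
\end{equation}
Since $|G-V(Du)|^2\le(a-a_B)|Du|^q$, it suffices to estimate
\[
I_1:=\fint_{B/4}(a-a_B)|Du|^q\dx\qquad\text{and}\qquad I_2:=\fint_{B/4}|V(Du)-V(Dv)|^2\dx .
\]
By \eqref{A3}, for $x\in B$,
\begin{equation}\label{freeze}
|A(x,\xi)-A_0(\xi)|\le c\,\omega H'(x,|\xi|)+L(a(x)-a_B)|\xi|^{q-1}.
\end{equation}

\emph{Step 1. The case $a_B\Psi^{(q-p)/p}\ge1$.} Here $r^\alpha\le\omega a_B$, so $a-a_B\le c\omega a_B$ on $B$. Hence $I_1\le c\omega\Psi$ and $H(x,\cdot)\sim\varphi$ on $B$. We may test both systems with $u-v$. Then \eqref{V}, \eqref{freeze}, \eqref{young} and \eqref{energy} give
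\[
I_2\le c\omega\fint_{B/4}\varphi'(|Du|)|Du-Dv|\dx\le c\omega\Psi .
\]

\emph{Step 2. Rescaling.} From now on $a_B\Psi^{(q-p)/p}<1$. With $\lambda:=\Psi^{1/p}$, replace $u$, $a$ and $A$ by
\[
\frac{u(x_0+rx)}{r\lambda},\qquad\lambda^{q-p}a(x_0+rx),\qquad\lambda^{1-p}A(x_0+rx,\lambda\xi),
\]
and rescale $v$ in the same way as $u$. We keep the value of $\omega$. Then \eqref{A1}, \eqref{A2} and \eqref{freeze} are preserved. Moreover $B=B_1$, $\Psi=1$, $a_B\le1$, and $a$ has H\"older constant $\ell=L\omega$. In particular, $a-a_B\le c\omega$ on $B_1$.

\emph{Step 3. Higher integrability up to a finite level.} Extend $v$ by $u$ outside $B_{1/4}$, and let $F:=H(\cdot,|Du|)+\varphi(|Dv|)$. By \eqref{energy}, $\fint_{B_1}F\dx\le c$. We claim that
\begin{equation}\label{RHF}
\fint_{B'}F\dx\le c\Big(\fint_{4B'}F^\vartheta\dx\Big)^{1/\vartheta}+c\,\omega\Big(\fint_{4B'}F\dx\Big)^{q/p}\qquad\text{whenever }4B'\Subset B_1 .
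\end{equation}
By \eqref{RH}, the right-hand side bounds $\fint_{2B'}H(x,|Du|)\dx$. If $2B'\subset B_{1/4}$, it also bounds $\fint_{B'}\varphi(|Dv|)\dx$, by the usual Caccioppoli inequality and \eqref{SP}. Otherwise $v-u$ vanishes on a fixed proportion of $4B'$. We then test the system for $v$ with $\eta^q(v-u)$, where $\eta$ is a standard cut-off function between $B'$ and $2B'$. If $r'$ is the radius of $B'$, this gives
\[
\fint_{B'}\varphi(|Dv|)\dx\le c\fint_{4B'}\varphi\Big(\frac{|v-u|}{r'}\Big)\dx+c\fint_{2B'}\varphi(|Du|)\dx,
\]
and \eqref{RHF} follows from \eqref{SP}.

Set $\Lambda:=\omega^{-1/(2q)}\ge1$. Then $\omega\Lambda^{q/p}\le\omega^{1/2}\le\Lambda^{-1}$. As $\omega$ is small, Lemma~\ref{gehring} applies to $F/c$ and yields
\begin{equation}\label{tail}
\int_{B_{1/4}\cap\{F>t\}}F\dx\le ct^{-\sigma}\qquad\text{for }0<t\le\Lambda .
\end{equation}
Splitting $B_{1/4}$ into $\{F\le\Lambda\}$ and $\{F>\Lambda\}$, we get $I_1\le c\omega\Lambda^{q/p}+c\Lambda^{-\sigma}\le c\Lambda^{-\sigma}$.

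\emph{Step 4. Lipschitz truncation.} The map $w:=u-v$ need not be an admissible test function for \eqref{system}. Let $w_K$ be given by Lemma~\ref{trunc} on $B_{1/4}$ with $K:=\varphi^{-1}(\Lambda)\le\Lambda$, and let $O:=\{Dw_K\ne Dw\}$. The function $\varphi(t)/t$ is increasing and $\varphi(|Dw|)\le cF$. Hence, by \eqref{tail},
\[
\Lambda|O|\le c\int_{\{|Dw|>K/2\}}\varphi(|Dw|)\dx\le c\Lambda^{-\sigma},\qquad\int_OF\dx\le\Lambda|O|+c\Lambda^{-\sigma}\le c\Lambda^{-\sigma}.
\]
Using \eqref{V} and testing both systems with $w_K$, we find
\[
I_2\le c\int_O|A_0(Du)-A_0(Dv)||Dw-Dw_K|\dx+cK\int_{B_{1/4}}|A_0(Du)-A(x,Du)|\dx .
\]
By \eqref{young}, the first integral is at most $c\int_O(F+\Lambda)\dx\le c\Lambda^{-\sigma}$. For the second we use \eqref{freeze} and
\[
H'(x,|Du|)\le c(1+F),\qquad(a-a_B)|Du|^{q-1}\le(a-a_B)^{\frac1q}(a|Du|^q)^{\frac{q-1}q}\le c\omega^{\frac1q}(1+F).
\]
So the second term is at most $cK\omega^{1/q}\le c\Lambda^{-1}$. The lemma follows with $\sigma_0:=\sigma/(2q)$.
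\end{proof}

\section{Decay estimates for excess functionals}\label{sec:decay}

Set
\[
\Theta(B):=\omega(B)^{\sigma_0},\qquad\beta_1:=\tfrac12\min\{\gamma,\sigma_0\alpha,\sigma_0\beta_0\}.
\]
If $B'\subset B$ have radii $r'$ and $r$, then $a_{B'}\ge a_B$. Therefore, for $K\ge1$,
\begin{equation}\label{Theta}
\Psi(B')\le K\Psi(B)\quad\Longrightarrow\quad\Theta(B')\le K(r'/r)^{2\beta_1}\Theta(B).
\end{equation}
We call $W$ a \emph{frozen field} on a ball $B$ if $W=V_\varphi(Dv)$, where $v\in W^{1,\varphi}(B;\R^N)$ solves $\Div A_0(Dv)=0$, with $\varphi=H(y,\cdot)$ and $A_0=A(y,\cdot)$ for some $y\in\Omega$. The smallness thresholds in this section may depend on the function $\kappa(\cdot)$ of \eqref{A5}, but only in the degenerate regime.

\subsection{One-step decay in the two regimes}

\begin{lemma}\label{frozen}
For every $\tau\in(0,\frac14]$ there is $\delta>0$ such that every frozen field $W$ on $B$ satisfies, with $c$ independent of $\tau$:
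\begin{itemize}
\item[(a)] if $E(W;B)\le\delta\Psi(W;B)$, then $E(W;\tau B)\le c\tau^2E(W;B)$;
\item[(b)] if $\Psi(W;B)\le\delta$, then $E(W;\tau B)\le c\tau^{2\gamma}\Psi(W;B)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume $E(W;B)>0$ and $\delta\le\frac12$. Define $Q$ by $V_\varphi(Q)=(W)_B$, so that $\varphi(|Q|)\ge\frac12\Psi(W;B)$. Conditions \eqref{A1}, \eqref{A2} and \eqref{A4} are preserved if $v$, $\varphi$, $A_0$ are replaced by $v/|Q|$, $\varphi(|Q|\cdot)/\varphi(|Q|)$, $|Q|A_0(|Q|\cdot)/\varphi(|Q|)$. So we may assume $B=B_1$, $|Q|=\varphi(1)=1$ and $e^2:=E(W;B_1)\le2\delta$.

Let $\psi:=\varphi_1$, $w:=v-Qx$ and $\mathcal A:=DA_0(Q)$. We have $\psi(t)\sim t^2$ for $t\le1$, and $\psi(t)\gtrsim t+\psi'(t)$ for $t\ge\frac12$. By Lemma~\ref{auto}(a) and \eqref{V}, the first hypothesis of Lemma~\ref{Aharm} holds on $B_{1/2}$ with $\mu=ce$, and $\mu\le1$ if $\delta$ is small. Using \eqref{A4} for $|\xi|\le\frac12$ and \eqref{V} otherwise, we get
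\[
|A_0(Q+\xi)-A_0(Q)-\mathcal A\xi|\le c\psi(|\xi|)^{\frac{1+\beta_0}2}+c\psi(|\xi|).
\]
The system for $v$ and Jensen's inequality then give
\[
\Big|\fint_{B_{1/2}}\ip{\mathcal ADw}{D\zeta}\dx\Big|\le ce^{\beta_0}\mu\|D\zeta\|_\infty\qquad\text{for }\zeta\in C_0^\infty(B_{1/2};\R^N).
\]
For small $\delta$, Lemma~\ref{Aharm} provides an $\mathcal A$-harmonic map $h$ with $\fint_{B_{1/2}}\psi(|Dw-Dh|)\dx\le\tau^{n+2}\psi(\mu)$. By Jensen's inequality $\fint_{B_{1/2}}|Dh|\dx\le c\mu$, and so $|Dh|+|D^2h|\le c\mu\le\frac12$ on $B_{1/4}$. In particular $|Q+Dh(0)|\sim1$, and \eqref{V} gives
\[
E(W;B_\tau)\le c\fint_{B_\tau}\psi(|Dw-Dh(0)|)\dx\le c\tau^2\psi(\mu)+c\psi(c\tau\mu)\le c\tau^2e^2 .
\]

(b) Let $A_\varphi(\xi):=\varphi'(|\xi|)\xi/|\xi|$, and let $h\in v+W_0^{1,\varphi}(B/2;\R^N)$ solve $\Div A_\varphi(Dh)=0$. Write $\Psi=\Psi(W;B)$, $\varepsilon=\tau^{n+2}$ and $\kappa=\kappa(\varepsilon)$. By minimality of $h$, $\fint_{B/2}\varphi(|Dv-Dh|)\dx\le c\Psi$. We test both systems with $v-h$, and use \eqref{A1}, \eqref{A5}, Young's inequality and Lemma~\ref{auto}(a) with $Z=0$:
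\begin{align*}
\fint_{B/2}|W-V_\varphi(Dh)|^2\dx&\le c\fint_{B/2}\big(\varepsilon+\mathbf 1_{\{|Dv|>\kappa\}}\big)\varphi'(|Dv|)|Dv-Dh|\dx\\
&\le c\varepsilon\Psi+c_\varepsilon\fint_{B/2}\mathbf 1_{\{|Dv|>\kappa\}}\varphi(|Dv|)\dx\le c\varepsilon\Psi+c_\varepsilon\kappa^{p(1-s_1)}\Psi^{s_1}.
\end{align*}
For small $\delta$ this is at most $c\tau^{n+2}\Psi$. It remains to apply Lemma~\ref{auto}(c) to $h$.
\end{proof}

\begin{lemma}\label{step}
There is $c_1$, depending only on the data, such that for every $\tau\in(0,\frac1{16}]$ there is $\delta(\tau)>0$ with the following properties. Let $B\Subset\Omega$ and $\Theta(B)\le\delta(\tau)$.
\begin{itemize}
\item[(a)] If $E(B)\le\delta(\tau)\Psi(B)$, then $E(\tau B)\le c_1\tau^2E(B)+c_1\tau^{-n}\Theta(B)\Psi(B)$.
\item[(b)] If $\Psi(B)\le\delta(\tau)$, or if $A$ is given by \eqref{model}, then $E(\tau B)\le c_1\tau^{2\gamma}\Psi(B)$.
\end{itemize}
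\end{lemma}

\begin{proof}
Let $W$ be the frozen field on $B/4$ given by Lemma~\ref{comp}. Then
\[
E(\tau B)\le2E(W;\tau B)+c\tau^{-n}\Theta(B)\Psi(B),\qquad\fint_{B/4}|W-(G)_B|^2\dx\le c\big(E(B)+\Theta(B)\Psi(B)\big).
\]
In case (a), the second inequality gives $E(W;B/4)\le c\delta(\tau)\Psi(B)$ and, for small $\delta(\tau)$, $\Psi(W;B/4)\ge\frac18\Psi(B)$. So Lemma~\ref{frozen}(a) applies on $B/4$, with $4\tau$ in place of $\tau$. In case (b) we have $\Psi(W;B/4)\le c\Psi(B)$. We require $\delta(\tau)\le\tau^{n+2}$ and apply Lemma~\ref{frozen}(b), or Lemma~\ref{auto}(c) in the model case.
\end{proof}

\subsection{Iteration in the nondegenerate regime}

\begin{lemma}\label{nondeg}
There is $\varepsilon_1\in(0,\frac12)$, depending only on the data, with the following property. Let $B\Subset\Omega$ have radius $r$, with $\Theta(B)\le\varepsilon_1$ and $E(B)\le\varepsilon_1\Psi(B)$, and let $\mathcal E:=E(B)+\Theta(B)\Psi(B)$. Then
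\[
E(B_{tr}(x))\le ct^{2\beta_1}\mathcal E\qquad\text{for }x\in B/2\text{ and }0<t\le\tfrac12 .
\]
Moreover, $G\in C^{0,\beta_1}(B/2)$ and $\sup_{B/2}|G-(G)_B|^2\le c\mathcal E$. The same holds for any frozen field on $B$ in place of $G$, with $\Theta$ replaced by $0$.
\end{lemma}

\begin{proof}
Fix $\tau\le\frac1{16}$ with $c_1\tau^2\le\frac12\tau^{2\beta_1}$. Let $M:=2^n+8c_1\tau^{-n-2\beta_1}$ and $B^k:=B_{\tau^kr/2}(x)$. We prove by induction that
\[
E(B^k)\le M\tau^{2\beta_1k}\mathcal E .
\]
This is clear for $k=0$. If it holds up to the index $k$, then
\begin{equation}\label{means}
|(G)_{B^k}-(G)_B|\le2^{n/2}E(B)^{1/2}+\tau^{-n/2}\sum_{j<k}E(B^j)^{1/2}\le c\mathcal E^{1/2}.
\end{equation}
Recall that $\mathcal E\le2\varepsilon_1\Psi(B)$. If $\varepsilon_1$ is small, independently of $k$, we deduce that $\frac12\Psi(B)\le\Psi(B^k)\le2\Psi(B)$ and $E(B^k)\le\delta(\tau)\Psi(B^k)$. By \eqref{Theta}, also $\Theta(B^k)\le2\tau^{2\beta_1k}\Theta(B)\le\delta(\tau)$. Lemma~\ref{step}(a) now gives
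\[
E(B^{k+1})\le\tfrac12M\tau^{2\beta_1(k+1)}\mathcal E+4c_1\tau^{-n}\tau^{2\beta_1k}\mathcal E\le M\tau^{2\beta_1(k+1)}\mathcal E .
\]
This completes the induction. The other assertions follow from Campanato's theorem and \eqref{means}. For a frozen field the proof is the same, with Lemma~\ref{frozen}(a) in place of Lemma~\ref{step}(a).
\end{proof}

\subsection{Iteration in the degenerate regime}

\begin{lemma}\label{deg}
There is $\varepsilon_2\in(0,\varepsilon_1)$ such that, if $B\Subset\Omega$, $\Theta(B)<\varepsilon_2$ and $\Psi(B)<\varepsilon_2$, then $G$ is of class $C^{0,\beta_1}$ near the centre of $B$. In the model case the condition on $\Psi(B)$ can be omitted.
\end{lemma}

\begin{proof}
Fix $\tau\le\frac1{16}$ with $c_1\tau^{2\gamma}\le\varepsilon_1\tau^{2\beta_1}$. Let $\varepsilon_2:=\min\{\delta(\tau),\tau^n\varepsilon_1\}$ and $B^k:=\tau^kB$. The hypotheses persist under small translations of $B$. By Campanato's theorem it therefore suffices to show that
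\begin{equation}\label{degdecay}
E(tB)\le ct^{2\beta_1}\Psi(B)\qquad\text{for }0<t\le1 .
\end{equation}
This is clear if $\Psi(B^k)\le\tau^{2\beta_1k}\Psi(B)$ for all $k$. Otherwise let $k+1$ be the first index for which that inequality fails. Then \eqref{degdecay} holds for $t\ge\tau^{k+1}/2$. By \eqref{Theta}, $\Theta(B^k)\le\Theta(B)$, and Lemma~\ref{step}(b) gives
\[
E(B^{k+1})\le\varepsilon_1\tau^{2\beta_1(k+1)}\Psi(B)\le\varepsilon_1\Psi(B^{k+1}).
\]
Also $\Psi(B^{k+1})\le\tau^{-n}\tau^{2\beta_1k}\Psi(B)$, whence $\Theta(B^{k+1})\le\tau^{-n}\Theta(B)\le\varepsilon_1$. Lemma~\ref{nondeg} on $B^{k+1}$ yields \eqref{degdecay} for the remaining $t$.
\end{proof}

\subsection{A second order estimate for frozen fields}

\begin{lemma}\label{second}
There is $s\in(2,4)$, depending only on the data, such that every frozen field $W$ on a ball $B$ of radius $r$ satisfies
\[
r^s\fint_{B/4}|DW|^s\dx\le c\Psi(W;B)^{s/2}.
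\]
\end{lemma}

\begin{proof}
Let $B'$ be a ball of radius $r'$ with $4B'\Subset B$. We claim that
\begin{equation}\label{cacc2}
(r')^2\fint_{B'}|DW|^2\dx\le cE(W;4B').
\end{equation}
Let $\varepsilon\in(0,\varepsilon_1]$ be a small constant depending on the data. If $E(W;4B')\ge\varepsilon\Psi(W;4B')$, then \eqref{cacc2} follows from Lemma~\ref{auto}(b). Otherwise, define $Q\ne0$ by $V_\varphi(Q)=(W)_{4B'}$. By Lemma~\ref{nondeg}, $|W-V_\varphi(Q)|^2\le c\varepsilon\varphi(|Q|)$ on $2B'$. For small $\varepsilon$, \eqref{V} gives $|Dv-Q|\le\frac12|Q|$ on $2B'$. There, the difference quotients of $v-Qx$ solve linear systems whose upper and lower ellipticity bounds are comparable to $\varphi''(|Q|)$. The linear Caccioppoli inequality yields
\[
(r')^2\fint_{B'}|D^2v|^2\dx\le c\fint_{2B'}|Dv-Q|^2\dx .
\]
Multiplying by $\varphi''(|Q|)$ and using \eqref{V}, we obtain \eqref{cacc2}.

By \eqref{cacc2} and the Sobolev--Poincar\'e inequality, $|DW|^2$ satisfies a reverse H\"older inequality with exponent $\frac n{n+2}$. We conclude by Gehring's lemma on $B/2$ and Lemma~\ref{auto}(b).
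\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:proof1}

\begin{proof}[Proof of Theorem~\ref{thm1}]
\emph{Step 1. The regular set.} Let $\Omega_0$ be the open set of points near which $G$ is of class $C^{0,\beta_1}$. Near such a point $Du$ is bounded. Since $\beta_1\le\alpha/2$,
\[
|V_{H(x,\cdot)}(Du(x))-V_{H(x,\cdot)}(Du(y))|\le|G(x)-G(y)|+\big(|a(x)-a(y)||Du(y)|^q\big)^{1/2}\le C|x-y|^{\beta_1}.
\]
By \eqref{V}, the square of the left-hand side controls $(|Du(x)|+|Du(y)|)^{p-2}|Du(x)-Du(y)|^2$. Thus $Du\in C^{0,\beta}_{\rm loc}(\Omega_0)$ with $\beta:=\beta_1\min\{1,2/p\}$.

By Lemmas~\ref{nondeg} and~\ref{deg}, if $x\in\Omega\setminus\Omega_0$, $B_r(x)\Subset\Omega$ and $\Theta(B_r(x))<\varepsilon_2$, then
\begin{equation}\label{bad}
E(B_r(x))>\varepsilon_1\Psi(B_r(x))\qquad\text{and}\qquad\Psi(B_r(x))\ge\varepsilon_2 .
\end{equation}
Consequently $x\in\Omega_0$ whenever $\limsup_{r\to0}\Psi(B_r(x))<\infty$ and $\liminf_{r\to0}E(B_r(x))=0$. This applies if $Du$ is continuous near $x$, so $\Omega_0=\Omega\setminus\Sigma_u$. We set
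\[
\Sigma_1:=\Big\{x\in\Sigma_u:\limsup_{r\to0}\Theta(B_r(x))>0\Big\},\qquad\Sigma_2:=\Sigma_u\setminus\Sigma_1 .
\]
In the model case $\Sigma_2=\emptyset$, by Lemma~\ref{deg}.

\emph{Step 2. The set $\Sigma_1$.} If $x\in\Sigma_1$, the definition of $\omega$ shows that $a(x)=0$, $q>p$ and
\[
\limsup_{r\to0}r^{-d_*}\int_{B_r(x)}H(y,|Du|)\dd y>0 .
\]
As $H(\cdot,|Du|)\in L^1(\Omega)$, there are no such points if $d_*\le0$. If $0<d_*<n$, they form an $\Ha^{d_*}$-null set by \cite[Section~2.4.3]{EG}.

\emph{Step 3. The set $\Sigma_2$.} Write the exponent of Lemma~\ref{second} as $s=2+3\varepsilon_0$, and let $\tau\in(0,\frac1{32}]$ be chosen below. The set $\Sigma_2$ is the union over $j\in\mathbb N$ of
\[
S_j:=\big\{x\in\Sigma_2:\ |x|\le j,\ B_{1/j}(x)\Subset\Omega,\ \Theta(B_r(x))<\min\{\varepsilon_2,\tau^{n+2}\}\text{ for all }r\le1/j\big\}.
\]
Fix $j$. For $r\le1/j$ define
\[
\mathcal N(r):=\sup\Big\{\sum_{y\in P}\Psi(B_r(y))^{s/2}:\ P\subset S_j\text{ is $r$-separated}\Big\}<\infty .
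\]
We claim that, with $c_2$ depending only on the data,
\begin{equation}\label{count}
\mathcal N(\tau r)\le c_2\tau^{s-n}\mathcal N(r).
\end{equation}
Let $\{x_i\}$ be a maximal $\frac r{32}$-separated subset of $S_j$, and let $\Psi_i:=\Psi(B_r(x_i))$. This subset splits into $c(n)$ sets that are $r$-separated, so $\sum_i\Psi_i^{s/2}\le c\mathcal N(r)$. Lemmas~\ref{comp} and~\ref{second} provide frozen fields $W_i$ with
\[
\fint_{B_{r/4}(x_i)}|G-W_i|^2\dx\le c\tau^{n+2}\Psi_i,\qquad r^s\fint_{B_{r/16}(x_i)}|DW_i|^s\dx\le c\Psi_i^{s/2}.
\]
Let $P\subset S_j$ be $\tau r$-separated. It is covered by the sets $P_i:=P\cap B_{r/32}(x_i)$. For $y\in P_i$ we have $B_{\tau r}(y)\subset B_{r/16}(x_i)$. By \eqref{bad} and Poincar\'e's inequality,
\[
\Psi(B_{\tau r}(y))^{s/2}\le cE(B_{\tau r}(y))^{s/2}\le c(\tau r)^s\fint_{B_{\tau r}(y)}|DW_i|^s\dx+c\tau^s\Psi_i^{s/2}.
\]
These balls have bounded overlap, and $P_i$ has at most $c\tau^{-n}$ elements. Hence the sum over $y\in P_i$ is at most $c\tau^{s-n}\Psi_i^{s/2}$. Summing over $i$ proves \eqref{count}.

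Now fix $\tau$ with $c_2\tau^{\varepsilon_0}\le1$, and let $r_k:=\tau^k/j$. By \eqref{count}, $\mathcal N(r_k)\le C_jr_k^{2+2\varepsilon_0-n}$. By the second inequality in \eqref{bad}, a maximal $r_k$-separated subset of $S_j$ has at most $\varepsilon_2^{-s/2}\mathcal N(r_k)$ elements. So $S_j$ is covered by at most $C_j'r_k^{2+2\varepsilon_0-n}$ balls of radius $r_k$. Letting $k\to\infty$, we get $\Ha^{n-2-\varepsilon_0}(S_j)=0$ if $n\ge3$, and $S_j=\emptyset$ if $n=2$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec:proof2}

In this section $N=1$ and $A$ is given by \eqref{model}. Constants $C$ may depend on the solution, or on the parameters of the construction.

\subsection{Everywhere regularity}
For $p\le n$ the point is to prove local boundedness, which we do as in \cite{HS} but with Lemma~\ref{cacc}. For $p>n$ we start from the H\"older estimate \eqref{holder}. That estimate is not new: see \cite{HO}, \cite{DJM} and the work of Baroni quoted in \cite{DJM}. Together with \cite{BCM} it already covers $q<q_\flat$. Step~3 below serves to include the endpoint.

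\begin{proof}[Proof of Theorem~\ref{thm2}(i)]
By Theorem~\ref{thm1} we may assume $q>p$.

\emph{Step 1. The case $p\le n$.} After rescaling, let $B_2\Subset\Omega$. For $k\ge1$ put
\[
k_i:=k(2-2^{-i}),\quad\rho_i:=1+2^{-i},\quad w_i:=(u-k_i)_+,\quad J_i:=\int_{B_{\rho_i}}\big(H(x,|Dw_i|)+w_i^p\big)\dx .
\]
The set $U_i:=B_{\rho_i}\cap\{u>k_{i+1}\}$ satisfies $|U_i|\le2^{p(i+1)}J_i$. We apply Lemma~\ref{cacc} and the embedding $W^{1,p\vartheta}\subset L^p$ to $w_{i+1}$. With H\"older's inequality, this gives
\[
J_{i+1}\le C^{i+1}\big(|U_i|^{1/\vartheta-1}J_i+|U_i|^{p-1}J_i+J_i^{q/p}\big).
\]
So $J_{i+1}\le C^{i+1}J_i^{1+\varepsilon}$ as long as $J_i\le1$, where $\varepsilon:=\min\{1/\vartheta,q/p\}-1>0$ and $C$ is independent of $k$. Since $J_0\to0$ as $k\to\infty$, for large $k$ we have $J_i\to0$, that is, $u\le2k$ in $B_1$. The same applies to $-u$, so $u$ is locally bounded. Now $q\le q_\flat=p+\alpha$, and in this range bounded local minimizers have a locally H\"older continuous gradient by \cite{CM2}.

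\emph{Step 2. A H\"older estimate for $p>n$.} Here $u$ is continuous. By Theorem~\ref{thm1} it suffices to show that a zero of $a$ does not belong to $\Sigma_1$. We may assume that this zero is the origin and that $u(0)=0$. Let $M(r):=\max_{\overline{B_r}}|u|$ and $\gamma_*:=\frac{p-n}{p-1}$. The condition $q\le q_\flat$ reads
\begin{equation}\label{flat}
(1-\gamma_*)(q-p)\le\alpha .
\end{equation}
Write $A=A(x,Du)$ and $\chi_k:=\min\{u_+/k,1\}$ for $k>0$. Testing with $\zeta\chi_k$, where $\zeta\in C_0^\infty(\Omega)$, we get
\begin{equation}\label{level}
\int\zeta\dd\mu_k=-\int\chi_k\ip A{D\zeta}\dx,\qquad\text{where }\ \mu_k:=\frac1k\mathbf 1_{\{0<u<k\}}\ip A{Du}\dx\ge0 .
\end{equation}
Fix $\zeta\ge0$ equal to $1$ near the origin, take $k=M(r)$, and argue likewise for $-u$. This gives $\int_{B_r}|Du|^p\dx\le CM(r)$ for small $r$. Morrey's inequality $M(r)^p\le cr^{p-n}\int_{B_r}|Du|^p\dx$ then yields
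\begin{equation}\label{holder}
M(r)\le Cr^{\gamma_*}.
\end{equation}

\emph{Step 3. Improvement to $M(r)=o(r^{\gamma_*})$.} By \eqref{level}, the measures $\mu_k$ converge weakly, as $k\to0$, to a Radon measure $\mu$. Let $\varepsilon\in(0,1)$ and $h:=\varepsilon r^{\gamma_*}$. Let $\eta$ be a cut-off function supported in $B_{4r}\setminus\overline{B_{r/4}}$, with $\eta=1$ on $B_{2r}\setminus B_{r/2}$ and $|D\eta|\le c/r$. Testing with $\eta^q(u_++h)^{1-p}\chi_k$ and letting $k\to0$, we find
\[
(p-1)\int_{\{u>0\}}\frac{\eta^q\ip A{Du}}{(u+h)^p}\dx\le h^{1-p}\int\eta^q\dd\mu+q\int_{\{u>0\}}\frac{\eta^{q-1}|A||D\eta|}{(u+h)^{p-1}}\dx .
\]
By \eqref{young}, and then by \eqref{holder}, \eqref{flat} and the bound $a\le cr^\alpha$ on $B_{4r}$,
\begin{align*}
\int\eta^q|D\log(u_++h)|^p\dx&\le ch^{1-p}\int\eta^q\dd\mu+c\int\frac{H(x,(u_++h)|D\eta|)}{(u_++h)^p}\dx\\
&\le Cr^{n-p}\big(\varepsilon^{1-p}\mu(B_{4r}\setminus\{0\})+1\big),
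\end{align*}
with $C$ independent of $\varepsilon$ and $r$. Since $\mu(B_{4r}\setminus\{0\})\to0$, the last bracket is at most $2$ for all small $r$. Morrey's inequality on the annulus then bounds the oscillation of $\log(u_++h)$ on $\partial B_r$ by $C$. By the minimum principle, $u_+$ vanishes somewhere on $\partial B_r$. Hence $u_+\le C\varepsilon r^{\gamma_*}$ on $\partial B_r$, and by the maximum principle in $B_r$. The same applies to $-u$, so $M(r)=o(r^{\gamma_*})$.

The usual Caccioppoli inequality and \eqref{flat} now give
\[
\Psi(B_r)\le c\Big(\frac{M(2r)}r\Big)^p+cr^\alpha\Big(\frac{M(2r)}r\Big)^q=o\big(r^{-p(1-\gamma_*)}\big).
\]
By \eqref{flat} again, $r^\alpha\Psi(B_r)^{(q-p)/p}\to0$. Thus $0\notin\Sigma_1$.
\end{proof}

\subsection{Singular sets of dimension close to $d_*$}
In both examples we write $x=(t,y)\in\R\times\R^m$, and $B'_\rho(y)$ denotes a ball in $\R^m$. If $\Omega$ is a cube and $g\in W^{1,p}(\Omega)$ has finite energy, the direct method gives a minimizer of $\int_\Omega H(x,|Du|)\dx$ in $g+W_0^{1,p}(\Omega)$, and this minimizer is a weak solution.

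The first example develops those of \cite{Zh,ELM,FMM,BDS1}. In \cite{BDS1} a Cantor set is placed either in the variable $t$ or in the variable $y$. We use a Cantor set in each.

\begin{proof}[Proof of Theorem~\ref{thm2}(ii)]
\emph{Step 1. Construction.} The condition $q>q_\flat$ means that $X_0:=\frac\alpha{q-p}<\min\{1,\frac m{p-1}\}$. In particular $d_*=n-X_0-(p-1)X_0>0$. We choose $X\in(X_0,1)$ close to $X_0$, and then $Y$ close to $(p-1)X$, such that
\begin{equation}\label{XY}
(p-1)X<Y<\min\{(q-1)X-\alpha,\ p-1,\ m\},\qquad d':=n-p'Y>d,
\end{equation}
where $p'=\frac p{p-1}$.

Let $K_1\subset[0,1]$ be the middle Cantor set of dimension $1-X$. Let $f\in C^{0,1-X}(\R)$ be its Cantor function, extended by $0$ on the left and by $1$ on the right. Let $K_2\subset[0,1]^m$ be the product of $m$ middle Cantor sets of dimension $1-Y/m$, with its natural probability measure $\mu$. Write $d_1(t):=\dist(t,K_1)$ and $d_2(y):=\dist(y,K_2)$. For $\rho$ in a bounded range we have the standard estimates
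\begin{equation}\label{cantor}
|\{d_1\le\rho\}|\le C\rho^X,\qquad|\{d_2\le\rho\}|\le C\rho^Y,\qquad\mu(B'_\rho(y))\le C\rho^{m-Y}.
\end{equation}
On $\Omega:=(-1,2)^n$ define
\[
a(t,y):=\big(d_1(t)-d_2(y)\big)_+^\alpha,\qquad g(t,y):=\frac12\int_{-1}^1f\big(t+\tau d_2(y)\big)\dd\tau .
\]
The function $g$ is locally constant on $\{d_1>d_2\}=\{a>0\}$, and $|Dg|\le Cd_2^{-X}$. By \eqref{cantor} and \eqref{XY},
\[
\int_\Omega|Dg|^p\dx\le C\int_{(-1,2)^m}d_2^{-(p-1)X}\dd y<\infty .
\]
The same bound holds uniformly when $d_2$ is replaced by $d_2+\varepsilon$, which shows that $g\in W^{1,p}(\Omega)$. For $\Lambda\ge1$ let $u$ be the minimizer with boundary values $\Lambda g$, and let $w:=u/\Lambda$. By minimality,
\begin{equation}\label{minw}
\int_\Omega|Dw|^p\dx\le C,\qquad\int_\Omega a|Dw|^q\dx\le C\Lambda^{p-q},
\end{equation}
with $C$ independent of $\Lambda$.

\emph{Step 2. Integration along tubes.} For $y\in K_2$ and $0<\rho<1$ let
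\[
\mathcal M(t,y,\rho):=\fint_{B'_\rho(y)}|Dw(t,z)|\dd z .
\]
Where $d_2<1$, the trace of $w$ is $0$ on $\{t=-1\}$ and $1$ on $\{t=2\}$. Let $\rho:[-1,2]\to(0,1)$ be $1$-Lipschitz. Integrating $\frac{\mathrm d}{\mathrm dt}w(t,y+\rho(t)z)$ over $t$ and averaging over $z\in B'_1(0)$, we get
\begin{equation}\label{tube}
\frac12\le\int_{-1}^2\mathcal M(t,y,\rho(t))\dd t .
\end{equation}
For a Borel set $J\subset K_2$, a number $\rho\in(0,1)$ and $k\in\{p,q\}$, H\"older's inequality, Fubini's theorem and \eqref{cantor} give
\begin{equation}\label{fub}
\int_J\mathcal M(t,y,\rho)\dd\mu(y)\le C\mu(J)^{1-1/k}\rho^{-Y/k}\Big(\int_{\{\dist(z,J)<\rho\}}|Dw(t,z)|^k\dd z\Big)^{1/k}.
\end{equation}
We use this with $J=K_2$, $k=q$ and $\rho=d_1(t)/2$. In the region of integration $a\ge(d_1/2)^\alpha$, so
\[
I_0:=\int_{-1}^2\int_{K_2}\mathcal M\big(t,y,\tfrac12d_1(t)\big)\dd\mu\dd t\le C\Big(\int_{-1}^2d_1^{-\frac{Y+\alpha}{q-1}}\dd t\Big)^{1-1/q}\Big(\int_\Omega a|Dw|^q\dx\Big)^{1/q}.
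\]
The first factor is finite because $\frac{Y+\alpha}{q-1}<X$. By \eqref{minw} we can fix $\Lambda$ so large that $I_0\le\frac14$.

\emph{Step 3. The singular set.} Suppose that the compact set $S:=\Sigma_u\cap(K_1\times K_2)$ satisfies $\Ha^d(S)=0$. Given a small $\varepsilon>0$, we cover $S$ by finitely many open balls $B_{r_i}(x_i)$, $x_i=(t_i,y_i)$, $i\ge1$, with $\sum_ir_i^d<\varepsilon$. We can take them concentric with distinct dyadic cubes of diameter $r_i$ that meet $S$. Let $U$ be the union of these balls, and set
\[
J_i:=K_2\cap B'_{r_i}(y_i),\qquad\rho_i(t):=(2r_i-|t-t_i|)_+ .
\]
For $y\in K_2$ and small $h>0$ with $h<\min_ir_i$, we apply \eqref{tube} with
\[
\rho(t):=\max\Big\{h,\ \tfrac12d_1(t),\ \max_{i:\,y\in J_i}\rho_i(t)\Big\}.
\]
If $\rho(t)=h$, then $d_1(t)\le2h$ and $(t,y)\notin U$. Now $Dw$ is bounded in a neighbourhood of the compact set $(K_1\times K_2)\setminus U$. So these $t$ contribute $O(h^X)$ to \eqref{tube} as $h\to0$, uniformly in $y$. Integrating with respect to $\mu$ and letting $h\to0$, we obtain
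\[
\frac12\le I_0+\sum_{i\ge1}I_i,\qquad I_i:=\int_{\{\rho_i>0\}}\int_{J_i}\mathcal M(t,y,\rho_i(t))\dd\mu\dd t .
\]
By \eqref{fub} with $k=p$, and since $Y<p-1$,
\[
I_i\le Cr_i^{\frac{m-Y}{p'}}\Big(\int_{\{\rho_i>0\}}\rho_i^{-\frac Y{p-1}}\dd t\Big)^{1/p'}\|Dw\|_{L^p(B_{4r_i}(x_i))}\le Cr_i^{d'/p'}\|Dw\|_{L^p(B_{4r_i}(x_i))}.
\]
The balls $B_{4r_i}(x_i)$ with a given value $r_i=r$ have bounded overlap, and there are at most $\varepsilon r^{-d}$ of them. By H\"older's inequality and \eqref{minw}, they contribute at most $C(\varepsilon r^{d'-d})^{1/p'}$. The possible values of $r$ form a geometric sequence in $(0,1)$, and $d'>d$. Therefore $\frac14\le C\varepsilon^{1/p'}$, which is false for small $\varepsilon$.
\end{proof}

\subsection{Failure of partial regularity}
Here thin tubes carry large boundary values into the domain. The mechanism is related to Giaquinta's example \cite{Gia} of a minimizer that is unbounded along a line, a phenomenon also found by Marcellini.

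\begin{proof}[Proof of Theorem~\ref{thm2}(iii)]
The condition $q>q_\sharp$ means that there is $\theta$ with
\[
\frac{m+\alpha}q<\theta<\frac{m-p}p .
\]
Let $\Omega:=(0,1)^n$, and let $K\subset(0,1)^m$ be a nonempty compact nowhere dense set with $|K|>1-\varepsilon$. Choose distinct points $y_j\in(0,1)^m\setminus K$ whose set of accumulation points is $K$. Each $y_j$ is isolated. So there are radii $\rho_j\to0$ such that the balls $B'_{3\rho_j}(y_j)$ are disjoint and contained in $(0,1)^m$, and $\sum_j\rho_j^{m-p-p\theta}<\infty$. With $\zeta\in C_0^\infty(B'_3(0))$ equal to $1$ on $B'_2(0)$, set
\[
a(t,y):=\dist\Big(y,\ \R^m\setminus\bigcup_jB'_{2\rho_j}(y_j)\Big)^\alpha,\qquad g(t,y):=\sum_j\rho_j^{-\theta}\zeta\Big(\frac{y-y_j}{\rho_j}\Big).
\]
Then $a\in C^{0,\alpha}(\overline\Omega)$, $g\in W^{1,p}(\Omega)$ and $a|Dg|=0$. Let $u$ be the minimizer with boundary values $g$.

On the tube $T_j:=(0,1)\times B'_{\rho_j}(y_j)$ we have $a\ge\rho_j^\alpha$, and the trace of $u$ on its ends equals $\rho_j^{-\theta}$. Since $u$ has finite energy,
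\[
\fint_{T_j}|u-\rho_j^{-\theta}|\dx\le\fint_{T_j}|\partial_tu|\dx\le C\Big(\rho_j^{-m-\alpha}\int_\Omega a|Du|^q\dx\Big)^{1/q}=o(\rho_j^{-\theta}).
\]
Hence, for every interval $I\subset(0,1)$, the mean of $u$ on $I\times B'_{\rho_j}(y_j)$ tends to infinity as $j\to\infty$. So $u$ is essentially unbounded in every neighbourhood of every point of $(0,1)\times K$, and this set is contained in $\Sigma_u$.
\end{proof}

\end{document}
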